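\documentclass[11pt,letterpaper]{article}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Tv}{Tv}

\begin{document}

\title{Radon and Tverberg Numbers for\\ Integer and Mixed-Integer Points}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study Tverberg's theorem under integrality constraints: how many points of $\Z^d\times\R^k$ guarantee a partition into $m$ parts whose convex hulls share a point of $\Z^d\times\R^k$? For $m=2$ this quantity is called the \emph{Radon number}. The known upper and lower bounds, which go back to Onn (1991), differ by a factor of order $d$.

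We remove this factor. For $k\geq1$ we show that the answer is exactly $(k+1)(m-1)2^d+1$ whenever $m$ is a prime power, and for every $m$ if $k=1$. This determines the Radon number of $\Z^d\times\R^k$ for all $d$ and all $k\geq 1$. For the lattice $\Z^d$ we show that the Radon number is $\Theta(2^d)$ and that the Tverberg number is $(1+o(1))\,m2^d$ as $m\to\infty$, uniformly in $d$.

Our tool is a continuous weight redistribution that resembles the one behind the bin packing algorithm of Goemans and Rothvoss.
\end{abstract}

\section{Introduction}

Let $S\subseteq\R^n$ and let $a_1,\ldots,a_N$ be points of $S$, not necessarily distinct. A \emph{Tverberg partition over $S$} into $m\geq2$ parts is a partition $T_1,\ldots,T_m$ of the indices with
\begin{equation}\label{eq:partition}
 S\cap\bigcap_{i=1}^m\conv\{a_j\mid j\in T_i\}\neq\emptyset .
\end{equation}
The \emph{Tverberg number} $\Tv(S,m)$ is the least $N$ for which such a partition always exists, and $r(S):=\Tv(S,2)$ is the \emph{Radon number}. Tverberg's theorem~\cite{Tve66} says that $\Tv(\R^k,m)=(k+1)(m-1)+1$. We are interested in the ground sets of integer and mixed-integer programming, $S=\Z^d$ and $S=\Z^d\times\R^k$.

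The corresponding question for Helly's theorem was answered long ago. The Helly number of $\Z^d$ is $2^d$ by the theorem of Doignon, Bell and Scarf~\cite{Doi73,Bel77,Sca77}, and that of $\Z^d\times\R^k$ is $(k+1)2^d$~\cite{Hof79,AW12}. Radon's theorem has been more resistant. Onn~\cite{Onn91} proved that $r(\Z^2)=6$ and that for $d\geq2$
\begin{equation}\label{eq:onn}
 \tfrac54\cdot 2^d+1\;\leq\; r(\Z^d)\;\leq\; d(2^d-1)+3 .
\end{equation}
For $d=3$, Bezdek and Blokhuis~\cite{BB03} lowered the upper bound to $17$. For general $m$, De Loera, La Haye, Rolnick and Sober\'on~\cite{DLRS17} showed that $\Tv(\Z^d,m)\leq d(m-1)2^d+1$.

Mixed-integer Radon numbers were studied by Averkov and Weismantel~\cite{AW12}. The work closest to ours is by De Loera, Hogan, Meunier and Mustafa~\cite{DHMM21}. They proved $\Tv(\Z^2,m)=4m-3$ for $m\geq3$ and $\Tv(\Z^3,m)\leq24m-31$, and for $d\geq 1$ they obtained
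\begin{equation}\label{eq:known}
 (k+1)(m-1)2^d+1\;\leq\;\Tv(\Z^d\times\R^k,m)\;\leq\; d\,(k+1)(m-1)2^d+1 .
\end{equation}
They also showed that the lower bound is the truth if $d\leq2$ and $k\geq1$. We are not aware of an earlier bound that avoids the factor of order $d$ in \eqref{eq:onn} or \eqref{eq:known}. More on the history of the problem can be found in the surveys~\cite{Eck00,BS18,DGMM19}.

It is easy to see where this factor comes from. The Doignon--Bell--Scarf theorem gives an integer point $z$ such that every closed halfspace containing $z$ contains at least $N/2^d$ of the given points. One then repeatedly removes a simplex that contains $z$. But a single simplex may take up to $d$ points out of a halfspace. To avoid this loss we will search for the point and the partition at the same time.

We write $[N]:=\{1,\ldots,N\}$, and $\supp(\lambda)$ is the set of nonzero coordinates of a vector $\lambda$. For $\lambda\geq0$ we call $|\lambda|:=\sum_j\lambda_j$ its \emph{weight}. By $q(t)$ we denote the smallest prime power that is at least $t$. Powers of two show that $q(t)\leq2t-2$ for $t\geq2$, and the theorem of Baker, Harman and Pintz~\cite{BHP01} on gaps between primes gives $q(t)=t+O(t^{0.525})$. Note that in \eqref{eq:partition} it is enough to find pairwise disjoint sets $T_i$, since unused indices can be added to any part.

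\section{Our contributions}

Our main result is that the lower bound in \eqref{eq:known} is exact in a wide range of cases.

\begin{theorem}\label{thm:main}
Let $d\geq0$, $k\geq1$ and $m\geq2$. If $m$ is a prime power or $k=1$, then
\[
 \Tv(\Z^d\times\R^k,m)=(k+1)(m-1)2^d+1 .
\]
In particular, $r(\Z^d\times\R^k)=(k+1)2^d+1$ for all $d\geq 0$ and $k\geq1$.
\end{theorem}

By Onn's lower bound, the formula fails for $k=0$. In that case we determine the Tverberg number up to an additive error below $2^d$ whenever $m$ is a prime power.

\begin{theorem}\label{thm:pure}
For all $d\geq0$ and $m\geq2$ one has
\[
 (m-1)2^d+1\;\leq\;\Tv(\Z^d,m)\;\leq\; q(m)\cdot2^d .
\]
In particular, $r(\Z^d)\leq2^{d+1}$.
\end{theorem}

Together with \eqref{eq:onn}, this settles the order of growth of the integer Radon number: it is $\Theta(2^d)$. For the parameters that Theorem~\ref{thm:main} does not cover, we do not obtain the exact value, but we do obtain its asymptotics.

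\begin{corollary}\label{cor:all}
Let $d,k\geq0$, $m\geq2$ and $t:=(k+1)(m-1)+1$. Then
\[
 (t-1)2^d+1\;\leq\;\Tv(\Z^d\times\R^k,m)\;\leq\;q(t)\cdot 2^d .
\]
The ratio of the two bounds is at most $2$, and it is $1+O(t^{-0.475})$ uniformly in $d$.
\end{corollary}

The idea behind these results has a parallel in bin packing. Goemans and Rothvoss~\cite{GR20} solved that problem for a constant number of item types by \emph{redistributing weight} among the integer points of a polytope while keeping the weighted sum fixed. They bound the support with a parity argument of Eisenbrand and Shmonin~\cite{ES06}, and they move the weight within a family of parallelepipeds that is chosen in advance, independently of the weights. We do not need their parallelepipeds, but we also fix a list of redistribution steps before seeing the weights. For us the benefit is that the outcome depends \emph{continuously} on the weights.

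\begin{theorem}[Structure Theorem]\label{thm:structure}
Let $x_1,\ldots,x_N\in\Z^d$ and $E:=\conv\{x_1,\ldots,x_N\}\cap\Z^d$. There are continuous maps $\gamma_z:\R^N_{\geq0}\to\R^N_{\geq0}$, one for each $z\in E$, such that for every $\lambda\in\R^N_{\geq0}$:
\begin{enumerate}
\item[(1)] $\sum_{z\in E}\gamma_z(\lambda)=\lambda$.
\item[(2)] $\sum_{j=1}^N\gamma_z(\lambda)_j\cdot(x_j-z)=0$ for all $z\in E$.
\item[(3)] The convex hull of $F:=\{z\in E\mid\gamma_z(\lambda)\neq0\}$ contains no integer points other than its vertices. In particular $|F|\leq2^d$.
\end{enumerate}
\end{theorem}

In words, any weight vector can be split continuously into at most $2^d$ pieces, each of which has an integral barycenter. To find a Tverberg partition, we split every part of a weighted partition in this way and record how far the pieces of different parts are from having a common barycenter. By (3), this record is a \emph{sparse} vector, and a theorem of Borsuk--Ulam type forces it to vanish somewhere.

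The same proof works for arbitrary discrete sets in place of $\Z^d$ and gives a colored version as well, see Section~\ref{sec:applications}.

\section{Preliminaries}

This section collects the known facts that we rely on. Call a finite set $F\subseteq\Z^d$ \emph{free} if every integer point of $\conv(F)$ is a vertex of $\conv(F)$. In that case $\conv(F)\cap\Z^d=F$, and all subsets of $F$, including the empty set, are free too. The following parity argument is the one from~\cite{Doi73,Bel77,Sca77,ES06}.

\begin{lemma}\label{lem:parity}
A free set $F\subseteq\Z^d$ has at most $2^d$ elements.
\end{lemma}
\begin{proof}
Otherwise two distinct points $x,x'\in F$ agree modulo $2$. Then $\frac12(x+x')$ is an integer point of $\conv(F)$ that is not a vertex.
\end{proof}

Our topological tools are those developed for the topological Tverberg theorem~\cite{BSS81,Oza87,Vol96}; see the book~\cite{Mat03} for an introduction. Let $q=p^a$ be a prime power and $G:=(\Z/p\Z)^a$. Homology and cohomology have coefficients in $\F_p$. A \emph{fixed point} of a $G$-space is a point fixed by all of $G$, and a map is \emph{equivariant} if it commutes with the action of $G$.

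\begin{theorem}[Borel, see {\cite[Chapter IV, \S1]{Hsi75}}]\label{thm:borel}
Let $G$ act simplicially on a finite simplicial complex $Y$. If the natural map $H^*(BG)\to H^*(EG\times_GY)$ is injective, then $Y$ has a fixed point.
\end{theorem}

This implies an extension of Dold's theorem~\cite{Dol83} to actions that need not be free. It is contained in the work of Volovikov~\cite{Vol00}, and we include the short derivation.

\begin{lemma}\label{lem:dold}
Let $s\geq1$ and let $D$ be an $(s-1)$-connected $G$-space. Let $G$ act simplicially on a finite simplicial complex $Y$ with $H^\ell(Y)=0$ for all $\ell\geq s$. If there is a continuous equivariant map $f:D\to Y$, then $Y$ has a fixed point.
\end{lemma}
\begin{proof}
Consider the Serre spectral sequences of $EG\times_GD\to BG$ and $EG\times_GY\to BG$. The differential $d_r$ that enters row $0$ starts in row $r-1$. For $D$, the rows $1,\ldots,s-1$ vanish, so $E_{s+1}^{*,0}(D)=H^*(BG)$. For $Y$, the rows from $s$ on vanish, so $E_{s+1}^{*,0}(Y)=E_\infty^{*,0}(Y)\subseteq H^*(EG\times_GY)$. By naturality, the composition
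\[
 H^*(BG)\longrightarrow E_{s+1}^{*,0}(Y)\stackrel{f^*}{\longrightarrow}E_{s+1}^{*,0}(D)=H^*(BG)
\]
is the identity. Hence the first map is injective and Theorem~\ref{thm:borel} applies.
\end{proof}

We will mostly use this in the following form.

\begin{lemma}\label{lem:sparse}
Let $s\geq1$, let $D$ be an $(s-1)$-connected $G$-space and let $G$ act on a finite set $V$. Let $u:D\to\R^V_{\geq0}$ be continuous and equivariant. Suppose that for every $\lambda\in D$ the set $\supp(u(\lambda))$ has at most $s$ elements and does not contain a complete $G$-orbit. Then $u(\lambda)=0$ for some $\lambda\in D$.
\end{lemma}
\begin{proof}
Let $Y$ be the simplicial complex of all subsets of $V$ that have at most $s$ elements and contain no complete orbit. Then $\dim Y\leq s-1$. Moreover $Y$ has no fixed point, since the support of a fixed point would be a nonempty union of orbits. If $u$ had no zero, then $\lambda\mapsto u(\lambda)/|u(\lambda)|$ would contradict Lemma~\ref{lem:dold}.
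\end{proof}

The space to which we apply these lemmas is the space of \emph{weighted partitions}
\[
 D_N:=\Big\{\lambda=(\lambda^i)_{i\in G}\;\Big|\;\lambda^i\in\R^N_{\geq0}\text{ with pairwise disjoint supports},\ \sum_{i\in G}|\lambda^i|=1\Big\},
\]
on which $G$ acts by translating the index $i$. It is the join of $N$ copies of a discrete set with $q$ points, and hence it is $(N-2)$-connected~\cite[Section 4.4]{Mat03}.

\section{Proof of the structure theorem}

The plan is the following. We start with the trivial splitting, in which the weight $\lambda_j$ sits at the point $x_j$. If the points that carry weight span a polytope with an integer point $z$ that is not a vertex, then we shift weight from the vertices to $z$ until one vertex is empty. This makes the polytope smaller. However, choosing the next step according to the current support would destroy continuity. We therefore perform one step for \emph{every} possible polytope, from large to small, whether or not that polytope is the current one.

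A \emph{splitting} is a family $\gamma=(\gamma_z)_{z\in E}$ of vectors in $\R^N_{\geq0}$ with
\begin{equation}\label{eq:balanced}
 \sum_{j=1}^N(\gamma_z)_j\,(x_j-z)=0\qquad\text{for all }z\in E .
\end{equation}
Its \emph{sum} is $\sum_z\gamma_z$ and its \emph{hull} is $Q(\gamma):=\conv\{z\in E\mid\gamma_z\neq0\}$. We begin with a single step.

\begin{lemma}\label{lem:step}
Let $z\in E$ and $W\subseteq E\setminus\{z\}$, and suppose that $z=\sum_{v\in W}\alpha_vv$ with $\alpha_v>0$ and $\sum_{v\in W}\alpha_v=1$. Then there is a continuous map $\gamma\mapsto\gamma'$ from splittings to splittings such that
\begin{enumerate}
\item[(a)] $\gamma'$ has the same sum as $\gamma$,
\item[(b)] $Q(\gamma')\subseteq Q(\gamma)$,
\item[(c)] $\gamma'_v=0$ for at least one $v\in W$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\tau:=\min_{v\in W}|\gamma_v|/\alpha_v$. If $\tau=0$, then we set $\gamma':=\gamma$, which satisfies (a)--(c). If $\tau>0$, then we let $\theta_v:=\tau\alpha_v/|\gamma_v|\in(0,1]$ and set
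\[
 \gamma'_v:=(1-\theta_v)\gamma_v\quad(v\in W),\qquad\qquad
 \gamma'_z:=\gamma_z+\sum_{v\in W}\theta_v\gamma_v .
\]
All other vectors stay as they are. Condition \eqref{eq:balanced} only has to be checked at $z$. Using \eqref{eq:balanced} for $\gamma_z$ and for each $\gamma_v$, we get
\[
 \sum_{j=1}^N(\gamma'_z)_j(x_j-z)=\sum_{v\in W}\theta_v|\gamma_v|\,(v-z)=\tau\sum_{v\in W}\alpha_v(v-z)=0 .
\]
Property (a) is clear. Since $\tau>0$, all points of $W$ lie in $Q(\gamma)$, and so does $z$. This gives (b). A point $v$ that attains the minimum in the definition of $\tau$ has $\theta_v=1$, which gives (c).

It remains to verify continuity. The number $\tau$ is a continuous function of $\gamma$, and on the open set where $\tau>0$ the formulas are continuous. Moreover $\|\gamma'-\gamma\|_1=2\tau$ always holds, so the map is also continuous at the points with $\tau=0$.
\end{proof}

For example, take $d=1$, $x_1=0$, $x_2=2$ and $\lambda_1\geq\lambda_2$. The step with $z=1$ and $W=\{0,2\}$ turns the trivial splitting into $\gamma_0=(\lambda_1-\lambda_2,0)$, $\gamma_1=(\lambda_2,\lambda_2)$ and $\gamma_2=0$.

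\begin{proof}[Proof of Theorem~\ref{thm:structure}]
Let $P_1,\ldots,P_L$ be all polytopes with vertices in $E$ that contain an integer point which is not a vertex. We sort them so that $|P_1\cap\Z^d|\geq\ldots\geq|P_L\cap\Z^d|$. For each $\ell$, fix an integer point $z_\ell\in P_\ell$ that is not a vertex, and write it as a convex combination with positive coefficients of a set $W_\ell$ of vertices of $P_\ell$. None of these choices involves $\lambda$.

Given $\lambda$, define the splitting $\gamma^{(0)}$ by $(\gamma^{(0)}_z)_j:=\lambda_j$ if $x_j=z$ and $(\gamma^{(0)}_z)_j:=0$ otherwise. For $\ell=1,\ldots,L$, obtain $\gamma^{(\ell)}$ from $\gamma^{(\ell-1)}$ by applying Lemma~\ref{lem:step} with $z_\ell$ and $W_\ell$. We set $\gamma_z(\lambda):=\gamma^{(L)}_z$. These maps are continuous and satisfy (1) and (2). Let us abbreviate $Q_\ell:=Q(\gamma^{(\ell)})$.

\medskip\noindent
{\bf Claim.} \emph{For $\ell=0,\ldots,L$ one has $Q_\ell\notin\{P_1,\ldots,P_\ell\}$.}

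\smallskip\noindent
{\bf Proof of claim.} We use induction, and there is nothing to show for $\ell=0$. Suppose that $Q_\ell=P_i$ with $i\leq\ell$. By (b) we have $Q_{\ell-1}\supseteq P_i$, so $z_i$ is an integer point of $Q_{\ell-1}$ that is not a vertex. Hence $Q_{\ell-1}=P_{i'}$ for some $i'$, and $i'\geq\ell$ by induction. Now $P_{i'}$ contains $P_i$, but by our ordering it has no more integer points than $P_i$. Both polytopes have integral vertices, so they are equal and $i=i'=\ell$. Thus $Q_\ell=P_\ell$, which means that $\gamma^{(\ell)}_v\neq0$ for every vertex $v$ of $P_\ell$. This contradicts (c) and proves the claim.

\medskip
So $Q_L$ is not on our list, and the set $F$ in (3) is free. By Lemma~\ref{lem:parity} it has at most $2^d$ elements.
\end{proof}

\section{Proof of the main theorem}\label{sec:main}

We now prove the upper bound in Theorem~\ref{thm:main}. The matching lower bound is recalled in Section~\ref{sec:lower}.

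\subsection{Splitting a weighted partition}\label{sec:setup}

Let $k\geq0$, let $a_j=(x_j,y_j)\in\Z^d\times\R^k$ for $j\in[N]$, and let $q=|G|$ be a prime power. Take $E$ and the maps $\gamma_z$ from Theorem~\ref{thm:structure}. For $\lambda\in D_N$, $i\in G$ and $z\in E$ we define
\[
 T_i:=\supp(\lambda^i),\qquad w_{i,z}:=|\gamma_z(\lambda^i)|,\qquad
 b_{i,z}:=\frac1{w_{i,z}}\sum_{j=1}^N\gamma_z(\lambda^i)_j\,y_j\in\R^k ,
\]
where $b_{i,z}$ is only defined if $w_{i,z}>0$. We also set
\[
 \omega_z:=\min_{i\in G}w_{i,z}\qquad\text{and}\qquad n_z:=|\{i\in G\mid w_{i,z}>0\}| .
\]
So $\omega_z>0$ holds if and only if $n_z=q$. All these quantities are functions of $\lambda$, and they have the following properties.
\begin{enumerate}
\item[(A)] The functions $w_{i,z}$ and $\omega_z$ are continuous, and $\sum_{i,z}w_{i,z}=1$. The function $b_{i,z}$ is continuous on the open set where it is defined, and it takes values in the bounded set $\conv\{y_1,\ldots,y_N\}$.
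\item[(B)] If $w_{i,z}>0$, then $(z,b_{i,z})\in\conv\{a_j\mid j\in T_i\}$. Indeed, $\gamma_z(\lambda^i)$ is supported on $T_i$ by (1), and the average of the $x_j$ with these weights is $z$ by (2).
\item[(C)] For each $i$, the set $\{z\mid w_{i,z}>0\}$ is free by (3). Hence $\sum_{z\in E}n_z\leq q\,2^d$.
\item[(D)] The action of $G$ on $\lambda$ translates the index $i$ of $w_{i,z}$ and $b_{i,z}$, because the same maps $\gamma_z$ are applied to every $\lambda^i$.
\end{enumerate}

\subsection{A prime power number of parts}\label{sec:primepower}

\begin{proof}[Proof of the upper bound in Theorem~\ref{thm:main} for $m=q$]
Let $\kappa:=(k+1)(q-1)$, $s:=\kappa\,2^d$ and $N:=s+1$, so that $D_N$ is $(s-1)$-connected. Since $k\geq1$ and $q\geq2$, we have $\kappa\geq q$.

Let $V:=G\times E\times\{0,\ldots,k\}$, where $G$ acts on the first factor. We define $u:D_N\to\R^V_{\geq0}$ by $u_{i,z,0}:=w_{i,z}-\omega_z$ and, for $c\in[k]$,
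\[
 u_{i,z,c}:=\begin{cases}
 \omega_z\cdot\big((b_{i,z})_c-\min_{i'\in G}(b_{i',z})_c\big)&\text{if }\omega_z>0,\\
 0&\text{if }\omega_z=0.
 \end{cases}
\]
The term in parentheses is bounded, so $u$ is continuous by (A). It is equivariant by (D). For every pair $(z,c)$, at least one of the $q$ numbers $u_{i,z,c}$ is zero. Hence $\supp(u)$ never contains a complete orbit.

Next, we count the nonzero coordinates that belong to a given $z$. If $n_z=q$, there are at most $(k+1)(q-1)=\kappa$ of them. If $n_z<q$, then $\omega_z=0$ and there are exactly $n_z$. As $\kappa\geq q$, the number is at most $\frac\kappa q\,n_z$ in both cases. With (C) we obtain
\begin{equation}\label{eq:count}
 |\supp(u)|\;\leq\;\frac{\kappa}{q}\sum_{z\in E}n_z\;\leq\;\kappa\,2^d\;=\;s .
\end{equation}
By Lemma~\ref{lem:sparse} there is a $\lambda\in D_N$ with $u(\lambda)=0$. By (A) we can pick $z$ such that $w_{i,z}>0$ for some $i$. Since $u_{i,z,0}=0$, we have $\omega_z>0$. The vanishing of the coordinates with $c\geq1$ then says that all $q$ points $b_{i,z}$ equal the same point $b$. By (B), the point $(z,b)\in\Z^d\times\R^k$ lies in $\conv\{a_j\mid j\in T_i\}$ for each of the $q$ disjoint sets $T_i$.
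\end{proof}

\subsection{One continuous coordinate}

If $k=1$, then we can dispense with the assumption on $m$. We create more than $m$ parts and afterwards merge some of them in pairs, using the order of the real line.

\begin{proof}[Proof of the upper bound in Theorem~\ref{thm:main} for $k=1$]
Let $\kappa:=2m-2$, $s:=\kappa\,2^d$ and $N:=s+1$. We use the prime power $q:=q(m)$, which satisfies $m\leq q\leq\kappa$. Let
\[
 \mathcal I:=\{I\subseteq G\mid q-m+1\leq|I|\leq m-1\} .
\]
Its members are nonempty proper subsets of $G$, and $2m-q-1$ different cardinalities occur. Let $V$ be the disjoint union of $G\times E$ and $\mathcal I\times E$, where $G$ acts by translation on the first factor. We define $u:D_N\to\R^V_{\geq0}$ by $u_{i,z}:=w_{i,z}-\omega_z$ and
\[
 u_{I,z}:=\begin{cases}
 \omega_z\cdot\max\big\{0,\ \min_{i\notin I}b_{i,z}-\max_{i\in I}b_{i,z}\big\}&\text{if }\omega_z>0,\\
 0&\text{if }\omega_z=0.
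 \end{cases}
\]
As before, $u$ is continuous and equivariant.

If $u_{I,z}>0$, then the values $b_{i,z}$ with $i\in I$ are strictly smaller than all the others. For a given $z$ this can happen for at most one set $I$ of each cardinality. The orbit of a nonempty proper subset of $G$ contains at least two sets of the same cardinality, so $\supp(u)$ contains no complete orbit in $\mathcal I\times E$. By the definition of $\omega_z$, it contains none in $G\times E$ either. A point $z$ with $n_z=q$ accounts for at most $(q-1)+(2m-q-1)=\kappa$ nonzero coordinates, and a point with $n_z<q$ accounts for exactly $n_z$. So \eqref{eq:count} holds again, and Lemma~\ref{lem:sparse} gives a $\lambda$ with $u(\lambda)=0$.

As in the previous proof, there is a $z$ with $\omega_z>0$. Rename the parts as $T_1,\ldots,T_q$ so that the values $b_i:=b_{i,z}$ satisfy $b_1\leq\ldots\leq b_q$. Since $u_{I,z}=0$ for all $I\in\mathcal I$, we have
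\[
 b_{q-m+1}=\ldots=b_m=:b .
\]
Now take the $2m-q$ sets $T_{q-m+1},\ldots,T_m$ together with the $q-m$ sets $T_\ell\cup T_{q+1-\ell}$ for $\ell=1,\ldots,q-m$. These are $m$ disjoint sets. By (B) and because $b_\ell\leq b\leq b_{q+1-\ell}$, each of the corresponding convex hulls contains $(z,b)$.
\end{proof}

\section{The pure integer case}\label{sec:pure}

For $k=0$ the inequality $\kappa\geq q$ fails, and the worst case in \eqref{eq:count} arises when no point $z$ is shared by all parts. Lemma~\ref{lem:sparse} would still give the bound $q\,2^d+1$. To save one more point, we use that the free sets form a contractible complex. This is known from the theory of convex geometries, see Edelman and Reiner~\cite{ER00}, and it also follows directly from Theorem~\ref{thm:structure}.

\begin{lemma}\label{lem:contractible}
Let $E\neq\emptyset$ be the set of integer points of a polytope. Then the simplicial complex $X$ of all free subsets of $E$ is contractible.
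\end{lemma}
\begin{proof}
Apply Theorem~\ref{thm:structure} to the list of all points of $E$. By (1) and (3), the map $\lambda\mapsto(|\gamma_z(\lambda)|)_{z\in E}$ takes the simplex $\{\lambda\in\R^E_{\geq0}\mid|\lambda|=1\}$ continuously to $X$. Suppose that $F:=\supp(\lambda)$ is already free and that $\gamma_z(\lambda)\neq0$. By (1) and (2), the vector $\gamma_z(\lambda)/|\gamma_z(\lambda)|$ expresses $z$ as a convex combination of $F$. Hence $z$ is a vertex of $\conv(F)$ and $\gamma_z(\lambda)$ is supported on $z$ alone. It follows from (1) that the map fixes $\lambda$. So $X$ is a retract of a simplex.
\end{proof}

The remaining argument is a topological Tverberg theorem for maps into a low-dimensional complex. Statements of this kind appear in the work of Karasev~\cite{Kar12}.

\begin{proof}[Proof of the upper bound in Theorem~\ref{thm:pure}]
Let $q:=q(m)$ and $N:=q\,2^d$. It suffices to find a Tverberg partition into $q$ parts, because parts can be merged. We use the notation of Section~\ref{sec:setup} with $k=0$. By (B), we are done if $\omega_z>0$ for some $\lambda$ and $z$. So assume that this never happens.

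Let $J$ be the simplicial complex of all sets $\sigma\subseteq G\times E$ for which $\{z\mid(i,z)\in\sigma\}$ is free for every $i\in G$. It is the join of $q$ copies of the complex $X$ from Lemma~\ref{lem:contractible}, so it is contractible and has dimension at most $N-1$. Let $Y\subseteq J$ consist of the faces that contain no complete orbit $G\times\{z\}$. Then $Y$ has no fixed point.

Any $(N-1)$-dimensional cycle of $Y$ is a cycle of $J$. It is therefore a boundary in $J$, and since $J$ has no $N$-dimensional faces, it is zero. As we work over a field, this shows that $H^\ell(Y)=0$ for all $\ell\geq N-1$. By (A), (C), (D) and our assumption, $\lambda\mapsto(w_{i,z})_{i,z}$ is a continuous equivariant map from $D_N$ to $Y$. This contradicts Lemma~\ref{lem:dold} with $s=N-1$.
\end{proof}

\begin{proof}[Proof of the upper bound in Corollary~\ref{cor:all}]
We use the reduction from~\cite{DHMM21}. Given $q(t)2^d$ points, Theorem~\ref{thm:pure} applied to their first $d$ coordinates yields $t$ parts and a $z\in\Z^d$ such that the convex hull of the $i$th part contains a point $(z,b_i)$. By Tverberg's theorem, the $t$ points $b_i\in\R^k$ can be divided into $m$ groups whose convex hulls intersect. We merge the parts according to these groups.
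\end{proof}

\section{Further applications}\label{sec:applications}

\subsection{Other discrete sets}

Let $S\subseteq\R^d$ be a nonempty set that has finitely many points in every bounded region. Define free subsets of $S$ as before, with ``point of $S$'' in place of ``integer point'', and suppose that their maximum size $h(S)$ is finite. By a theorem of Hoffman~\cite{Hof79}, this is the Helly number of $S$. The bound from~\cite{DLRS17} is $\Tv(S,m)\leq d(m-1)h(S)+1$. We obtain bounds in which the dimension does not appear.

\begin{theorem}
Theorems~\ref{thm:main} and~\ref{thm:pure} and Corollary~\ref{cor:all} remain true if $\Z^d$ is replaced by $S$ and $2^d$ is replaced by $h(S)$.
\end{theorem}
\begin{proof}
The proofs of the upper bounds use two facts about $\Z^d$: the set $E$ is finite, and free sets have at most $2^d$ elements. The lower bound in Lemma~\ref{lem:lower} below uses only that there is a free set with exactly $2^d$ elements. For $S$ and $h(S)$, all three facts hold by assumption.
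\end{proof}

\subsection{Colored partitions}

We also get an integer version of the colored Tverberg theorem of \v{Z}ivaljevi\'c and Vre\'cica~\cite{ZV92}, which corresponds to $d=0$.

\begin{theorem}
Let $d,k\geq0$, let $q$ be a prime power and let $C:=(k+1)2^d$. Suppose we are given $C$ color classes with $2q-1$ points of $\Z^d\times\R^k$ each. Then there are $q$ disjoint sets, each with at most one point of every color, whose convex hulls share a point of $\Z^d\times\R^k$.
\end{theorem}
\begin{proof}
Let $N:=C(2q-1)$. As in~\cite{ZV92}, let $D\subseteq D_N$ be the $G$-invariant subspace on which every $T_i$ has at most one index of each color. It is the join of $C$ chessboard complexes of format $(2q-1)\times q$. Each of them is $(q-2)$-connected~\cite{BLVZ94}, so $D$ is $(Cq-2)$-connected. In Sections~\ref{sec:primepower} and~\ref{sec:pure}, the number of points served only to make the domain $(s-1)$-connected, where $s=C(q-1)$ for $k\geq1$ and $s=Cq-1$ for $k=0$. Both arguments therefore apply to $D$.
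\end{proof}

\section{The main theorem is tight}\label{sec:lower}

The lower bounds in Theorems~\ref{thm:main} and~\ref{thm:pure} and Corollary~\ref{cor:all} are known~\cite{Eck00,AW12,DHMM21}. For completeness we recall the construction.

\begin{lemma}\label{lem:lower}
For all $d,k\geq0$ and $m\geq2$ one has $\Tv(\Z^d\times\R^k,m)\geq(k+1)(m-1)2^d+1$.
\end{lemma}
\begin{proof}
Let $F:=\{0,1\}^d$ and let $v_0,\ldots,v_k\in\R^k$ be affinely independent. Take $m-1$ copies of each point of $F\times\{v_0,\ldots,v_k\}$. Suppose that $(z,b)\in\Z^d\times\R^k$ lies in the convex hulls of $m$ disjoint parts. Since $F$ is free, $z$ is a vertex of $\conv(F)$. So only points of the form $(z,v_\ell)$ can occur in a convex combination for $(z,b)$. Choose $\ell$ such that the barycentric coordinate of $b$ at $v_\ell$ is positive. Then each of the $m$ parts needs a copy of $(z,v_\ell)$, but there are only $m-1$ copies.
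\end{proof}

\paragraph{Open problems.}

The exact value of $r(\Z^d)$ remains open. If a set in $\Z^d$ has no integer Radon partition, then neither do two copies of it placed in $\Z^d\times\{0,1\}$. Hence $(r(\Z^d)-1)/2^d$ is nondecreasing, and by \eqref{eq:onn} and Theorem~\ref{thm:pure} it converges to a constant between $5/4$ and $2$. It would be interesting to determine this constant.

We also ask whether $\Tv(\Z^d,m)=(m-1)2^d+1$ once $m$ is large enough in terms of $d$. By Theorem~\ref{thm:main} for $\Z^{d-1}\times\R$, this many points always admit a partition with a common point in which all coordinates but the last one are integral. Similarly, we do not know whether the prime power assumption in Theorem~\ref{thm:main} is needed for $k\geq2$.

Finally, our proofs do not give an efficient algorithm. If $d$ is fixed and $k$ is part of the input, can a Radon partition of $(k+1)2^d+1$ rational points over $\Z^d\times\R^k$ be found in polynomial time?

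\end{document}
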